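\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\red}{\mathrm{red}}
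\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\ebar}{\overline{\epsilon}}
\newcommand{\m}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}

\title{Descent of torsion classes and Serre's conjecture over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a descent theorem for the automorphy of two-dimensional mod $p$ Galois representations of an imaginary quadratic field $K$. It constructs mod $p$ Bianchi eigenclasses without requiring a geometric lift of the representation. We deduce Serre's conjecture for icosahedral mod $5$ representations of $G_K$ that do not come from $\Q$, under a local condition at $5$. For larger $p$ we show that the corresponding statement follows from Langlands' conjectural descent for $\GL_4$ in characteristic $0$.
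\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be an imaginary quadratic field and let
\[ \rhobar : G_K \to \GL_2(\overline{\F}_p) \]
be continuous and irreducible. The analogue of Serre's conjecture \cite{Fig, Sen} predicts that $\rhobar$ is automorphic, in the sense that it is attached to a Hecke eigenclass in the mod $p$ cohomology of a Bianchi manifold (see \S \ref{subsec_notation}). Such classes need not lift to characteristic $0$. Scholze \cite{Sch15} attached Galois representations to them. In the other direction, the known results for non-solvable image begin with a lift of $\rhobar$ to characteristic $0$. For example, when $\rhobar$ is valued in $\GL_2(\F_5)$ and has cyclotomic determinant, it comes from an elliptic curve over $K$, and one can appeal to \cite{AKT23, CN, OAI}.

Over a totally real field, Allen, Khare and Thorne \cite{AKT21} treat many projective representations $\sigma : G_K \to \PGL_2(\F_5)$ which come from elliptic curves only after a solvable base change. To return to the ground field they lift $\sigma$ to a geometric representation by the method of Khare and Wintenberger \cite{KW}. That method fails over an imaginary quadratic field, where such lifts are not expected to exist in general. We give a substitute for it, and obtain the following result. Here $\Delta : \PGL_2(\F_p) \to \F_p^\times / (\F_p^\times)^2$ is the determinant, $c$ is complex conjugation, and $\ebar$ is the mod $p$ cyclotomic character.

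\begin{theorem}\label{thm_five}
Let $K$ be an imaginary quadratic field in which $p = 5$ splits, and let $\sigma : G_K \to \PGL_2(\F_p)$ satisfy the following conditions:
\begin{enumerate}
\item The image of $\sigma \times \sigma^c$ contains $\PSL_2(\F_p) \times \PSL_2(\F_p)$.
\item $\Delta \circ \sigma$ extends to a character of $G_\Q$ of order at most $2$.
\item For each $v | p$, $\sigma|_{G_{K_v}}$ is upper triangular in some basis of $\F_p^2$, and the ratio $\chi_v$ of its diagonal entries is not a power of $\ebar$.
\end{enumerate}
Then $\sigma$ is automorphic.
\end{theorem}

This applies, for instance, to every $A_5$-extension of $K$ which is not Galois over $\Q$, and in which the two primes above $5$ are unramified with Frobenius of order $2$. The theorem is a consequence of a descent theorem which is valid for all $p \geq 5$ and all finite coefficient fields. We say that \emph{descent holds} for a Galois CM extension $L / K$ if the following is true. Whenever $r : G_K \to \GL_4(\overline{\Q}_p)$ satisfies $r^c \cong r^\vee \epsilon^{-3}$, and $r|_{G_L}$ is irreducible and attached to a regular algebraic, conjugate self-dual, cuspidal (RACSDC) automorphic representation, then $r$ is attached to one too. Langlands' conjectures predict that descent always holds. It is known when $L / K$ is solvable \cite[Lemma 1.4]{BLGHT}.

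\begin{theorem}\label{thm_descent}
Let $p \geq 5$ split in the imaginary quadratic field $K$, and let $\rhobar : G_K \to \GL_2(\overline{\F}_p)$ be a representation. Let $L / K$ be a Galois CM extension for which descent holds (for example, a solvable one). Suppose that:
\begin{enumerate}
\item $(\rhobar \times \rhobar^c)(G_L)$ contains a conjugate of $\SL_2(\F_p) \times \SL_2(\F_p)$.
\item Some prime $q$ with $q \equiv 1 \bmod 3$ and $q \not\equiv 0, 1 \bmod p$ splits completely in the extension of $L$ cut out by $\Proj(\rhobar)$.
\item For each $v | p$, $\rhobar|_{G_{K_v}}$ has a subcharacter $\chi_{v, 1}$, with quotient $\chi_{v, 2}$. For $w | v$, the restriction of $\chi_{v, 1} / \chi_{v, 2}$ to $G_{L_w}$ is neither $1$ nor $\ebar$.
\item $\rhobar|_{G_L} \cong \overline{r_\iota(\pi)}$ for a cuspidal automorphic representation $\pi$ of $\GL_2(\A_L)$ of weight $0$. At each $w | v | p$, $\pi$ is $\iota$-ordinary and has pro-$p$ Iwahori-fixed vectors, and its ordinary eigenvalues give the ordered pair $(\chi_{v, 1}, \chi_{v, 2})$ modulo $p$.
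\end{enumerate}
Then $\rhobar$ is automorphic.
\end{theorem}

We do not prove Serre's conjecture in general. For $p \geq 7$ the field $L$ that we can construct need not be solvable, and the conclusion is conditional.

\begin{theorem}\label{thm_all_p}
Suppose that descent holds for every Galois CM extension of $K$. Then Theorem \ref{thm_five} holds for every prime $p \geq 5$ split in $K$, provided that, when $p \equiv 3 \bmod 4$, no $\chi_v \ebar^{\,i}$ is the unramified quadratic character.
\end{theorem}

The proof of Theorem \ref{thm_descent} concerns the reducible representation $\rbar = \rhobar \oplus \rhobar^{c, \vee} \ebar^{-3}$, and has three steps.

The first is a Taylor--Wiles method for $\rbar$. The usual auxiliary primes do not affect the off-diagonal part of the dual Selmer group. We use primes at which the two summands share a Frobenius eigenvalue. The local deformation problem is then singular, but the primes can be linked to each other so that the patched deformation ring has an integral determinantal tangent cone.

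The second step produces a cusp form on $U(2, 2)$ over $\Q$ with residual representation $\rbar$. This is where descent in characteristic $0$ is used.

The third step reverses Scholze's construction. If $\rhobar$ were not automorphic, the boundary of the Shimura variety for $U(2,2)$ would not contribute to cohomology localised at $\rbar$, and the patched cohomology would have maximal depth. The Galois action on it gives maps $x$, $y$ between two of its summands, and $xy$ lies in the reducibility ideal. We use congruences with forms that have a supercuspidal block at $p$ to show that $x$ and $y$ are both surjective at a reducible point. This is a contradiction.

\begin{remark}
Dotto and Thorne \cite{DT} have recently given a different extension of the Taylor--Wiles method to reducible representations, in rank $2$. We borrow several ideas from elsewhere. Patching by ultraproducts and congruences to supercuspidal types are from \cite{Sch18}. Our choice of primes is modelled on the transverse conditions of Mazur and Rubin \cite{MR}, and our use of discriminants to lower the level on Newton and Thorne \cite{NT}. Our patched modules need not be finitely generated, and we treat them in the spirit of Brochard \cite{Bro} and Hochster \cite{Hoc}. The depth argument in the last step is related to that of Calegari and Geraghty \cite{CG}.
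\end{remark}

The three steps occupy \S \ref{sec_deforming}, \S \ref{sec_lifting} and \S \ref{sec_descent}. In \S \ref{sec_five} we deduce Theorems \ref{thm_five} and \ref{thm_all_p}.

\subsection{Notation}\label{subsec_notation}

We fix $K$, a prime $p \geq 5$ split in $K$, a prime $\mathfrak p | p$ of $K$, and $\iota : \overline{\Q}_p \cong \mathbb C$. We write $\cO$ for the integers of a finite extension of $\Q_p(\zeta_p)$, with uniformiser $\varpi$ and residue field $k$. We write $\m$ for the maximal ideal of whichever local ring is under discussion. We follow \cite{ACC} for the normalisation of $r_\iota$ and of Hodge--Tate weights, and for the terms `$\iota$-ordinary' and `decomposed generic'. If $F \supset K$ is a CM field, then $F^+$ is its maximal totally real subfield and $d = [F^+ : \Q]$. For a representation $\rho$ of $G_F$ we put $\rho' = \rho^{c, \vee} \epsilon^{-3}$.

We call $\rhobar : G_K \to \GL_2(\overline{\F}_p)$ automorphic if, for some neat level $U \subset \GL_2(\A_K^\infty)$, there is an eigenclass in $H^*(X_U, \overline{\F}_p)$ on which $X^2 - T_v X + q_v S_v$ acts as the characteristic polynomial of $\rhobar(\Frob_v)$ for almost all $v$. Here $X_U$ is the locally symmetric space of level $U$. Automorphy is preserved by twisting and by $\rhobar \mapsto \rhobar^c$. A projective representation is automorphic if its linear lifts, which exist by Tate's theorem, are automorphic.

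\section{Deforming reducible representations}\label{sec_deforming}

Until the end of \S \ref{sec_descent} we fix $\rhobar$, $L$ and $\pi$ as in Theorem \ref{thm_descent}. We may assume $L \neq K$. Let $S$ be a finite set of rational primes containing $p$ and the primes at which $L$, $\rhobar$ or $\pi$ ramifies. We also include in $S$ the primes of the level chosen in the proof of Proposition \ref{prop_residual}, which depends only on $\pi$.

\subsection{The residual representation}

We begin by twisting. Choose an even $f$ such that $\rhobar$ and its eigenvalues are defined over $\F_{p^f}$. Let $b$ be a large odd prime, and let $\ell_1$, $\ell_2$ be primitive prime divisors of $p^b - 1$ and $p^{fb} - 1$. Put $m = 3 \ell_1 \ell_2$ and $k = \F_p(\mu_m) = \F_{p^{fb}}$. Then $-1$ is not a power of $p$ modulo $m$.

By hypothesis (2) and the Chebotarev theorem, there is a prime $q_0 \notin S$ which splits completely in $L(\Proj(\rhobar), \mu_m)$, with $q_0 \not\equiv 1 \bmod p$, and modulo which no member of $S$ is an $\ell_1$th power. We twist $\rhobar$ and $\pi$ by a Dirichlet character of order $m$ and conductor $q_0$, and add $q_0$ to $S$.

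Call a CM field $F \supset K$ \emph{admissible} if hypotheses (1) and (3) hold with $F$ in place of $L$, the prime $q_0$ splits completely in $F$, and the residue degrees of $F$ above $S$ are prime to $\ell_1$. Both $K$ and $L$ are admissible. For the rest of this section $F$ is admissible. The twist ensures the following.
\begin{itemize}
\item[(a)] A decomposition group at $q_0$ acts by scalars in $\rhobar$ and $\rhobar'$, and $\ebar$ is non-trivial on it. The inertia group acts through $\{ (t, t^{-1}) : t \in \mu_m \}$.
\item[(b)] If $v$ lies above $S$, no constituent of $\rhobar|_{G_{F_v}}$ is a twist by a power of $\ebar$ of a constituent of $\rhobar'|_{G_{F_v}}$.
\end{itemize}
For (b) away from $q_0$, compare the $\ell_1$-parts of the Frobenius eigenvalues. By (a) and the Chebotarev theorem, $\rhobar \oplus \rhobar'$ is decomposed generic.

Extend $\rhobar \oplus \rhobar'$ to a homomorphism $\rbar : G_{F^+} \to \mathcal G_4(k)$ with multiplier $\ebar^{-3}$, where $\mathcal G_4$ is the group of \cite{CHT}. Complex conjugation is then given by a symmetric matrix $J$. We have
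\[ \ad \rbar = \mathrm{Ind}_{G_F}^{G_{F^+}} \ad \rhobar \ \oplus\ A^+ \ \oplus\ A^-, \]
where $A^+$ extends $\Hom(\rhobar', \rhobar)$ and $A^-$ is its dual. Each complex conjugation fixes exactly a line in each of $A^\pm$, namely the antisymmetric $2 \times 2$ matrices. By hypothesis (1), $A^\pm$ is absolutely irreducible on $G_{F(\zeta_{p^\infty})}$. By (b), it has no cohomology at the places above $S - \{ p \}$.

For $v | \mathfrak p$, let $(\chi_1, \chi_2)$ and $(\chi_1', \chi_2')$ be the pairs (subcharacter, quotient) of $\rhobar|_{G_{F_v}}$ and $\rhobar'|_{G_{F_v}}$ given by hypothesis (3). Put $(h_1, h_2, h_3, h_4) = (0, 1, 3, 7)$. We impose the following condition on liftings $r$ of $\rbar$.
\begin{itemize}
\item[(Ord)] For each $v | \mathfrak p$, $r|_{G_{F_v}}$ has an increasing filtration whose graded pieces lift $\chi_1, \chi_1', \chi_2', \chi_2$, in that order. On inertia, the $i$th piece is $\epsilon^{-h_i}$ times a character of order prime to $p$.
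\end{itemize}
The ratio of any of these four residual characters to a later one is neither $1$ nor $\ebar$. So the filtration is unique, and the condition is formally smooth, with tangent space of dimension $h^0(F_v, \ad \rbar) + 6[F_v : \Q_p]$; see \cite[\S 2.4.2]{CHT}. This space is the sum of the usual ordinary conditions for $\ad \rhobar$ at $v$ and $v^c$, and of a space of dimension $2 [F_v : \Q_p]$ for each of $A^\pm$.

\begin{lemma}\label{lem_cuspidal}
Let $\Pi$ be a regular algebraic representation of $\GL_4(\A_F)$ which is an isobaric sum of conjugate self-dual discrete automorphic representations, with $\overline{r_\iota(\Pi)} \cong \rhobar \oplus \rhobar'$. Then $\Pi$ is cuspidal. If $r_\iota(\Pi)$ satisfies (Ord), then it is irreducible.
\end{lemma}
\begin{proof}
Otherwise $\rhobar'$ would be isomorphic to $\rhobar$ or $\rhobar \ebar^{\pm 1}$, so $\Pi$ is cuspidal. In particular $r_\iota(\Pi)$ is pure of weight $3$. If it satisfied (Ord) and had a summand $\rho$ lifting $\rhobar$, then $\det \rho$ would have Hodge--Tate weights $h_1 + h_4 = 7$ and $6 - h_2 - h_3 = 2$ at conjugate embeddings. It would then have weight $9$, not $6$.
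\end{proof}

\subsection{Graded deformation rings}

Choose $\delta \in G_F$, generating a procyclic group of order prime to $p$, with $\rhobar(\delta) = t \alpha$ and $\rhobar'(\delta) = t^{-1} \beta$. Here $t$ has order $m$, and $\alpha, \beta \in \SL_2$ have orders $4$ and $3$. Both $\rbar(\delta)$ and $\wedge^2 \rbar(\delta)$ have distinct eigenvalues. We take $\rbar(\delta)$ to be diagonal. Choose non-zero entries $\rbar(g_1)_{12}$ and $\rbar(g_2)_{34}$, with $g_1, g_2 \in G_F$, and a non-zero entry of $J$. Call a lifting \emph{normalised} if $r(\delta)$ and these three entries are the Teichm\"uller lifts of their reductions. Every lifting is strictly equivalent to a normalised one.

If $Q$ is a finite set of places of $F^+$, let $R_Q$ represent the normalised liftings which have multiplier $\epsilon^{-3}$, are unramified outside $S \cup Q$, and satisfy (Ord). It is a hull for the corresponding deformation problem. Conjugation by $\mathrm{diag}(t, t, t^{-1}, t^{-1})$ makes it a completed graded ring $\prod_{j \in \Z} R_{Q, j}$, in which the upper right block of $r|_{G_F}$ has degree $1$ and the lower left block has degree $-1$. We put
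\[ I = R_{Q, 1} R_{Q, -1}, \qquad R_Q^\red = R_{Q, 0} / I. \]

\begin{lemma}\label{lem_traces}
The ring $R_Q$ is topologically generated by the entries of $r|_{G_F}$, and $R_{Q, 0}$ is topologically generated by its traces.
\end{lemma}
\begin{proof}
The first assertion holds on tangent spaces, because restriction to $G_F$ is injective on $H^1$. The diagonal idempotents lie in $\cO[r(\delta)]$. So every cyclic product of entries $r(\gamma_1)_{i_1 i_2} r(\gamma_2)_{i_2 i_3} \cdots r(\gamma_n)_{i_n i_1}$ lies in the closed subring generated by traces. Choose $g$ with $r(g)_{21}$ a unit. Since $r(g_1)_{12} \in \cO^\times$, the subring contains $r(g)_{21}$, and then every entry of the first diagonal block. The second block is treated in the same way. A product of entries of degrees $1$ and $-1$ can now be completed to a cyclic product using units of the subring.
\end{proof}

An irreducible $r_\iota(\Pi)$ as in Lemma \ref{lem_cuspidal} extends to $\mathcal G_4$ with multiplier $\epsilon^{-3}$, by \cite{BC}. If it satisfies the local conditions, it arises from a $\overline{\Z}_p$-point of $R_Q$: diagonalise the image of $\delta$, and rescale the basis so that both off-diagonal blocks vanish residually. By Lemma \ref{lem_traces}, $R_{Q, 0}$ therefore acts, through Hecke operators, on the modules of automorphic forms considered below.

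Let $H \subset G_F$ be the common kernel of $\rbar$ and $\epsilon$. Let $H^p$ be the closed subgroup generated by the $p$th powers in $H$.

\begin{lemma}\label{lem_image}
Let $\fo$ be a complete discrete valuation ring over $\cO$ with finite residue field, and let $r : G_F \to \GL_4(\fo)$ lift $\rhobar \oplus \rhobar'$. In characteristic $0$, assume that $r$ has distinct Hodge--Tate weights. In characteristic $p$, assume that $r$ comes from $R_\emptyset$ and that its trace is not $k$-valued.
\begin{enumerate}
\item If $r$ is absolutely irreducible, then the Zariski closure of $r(H^p)$ contains $\SL_4$.
\item If $\gamma \in G_F$ and both $\rhobar(\gamma)$ and $\rhobar'(\gamma)$ are regular semisimple, then $r(\gamma h)$ has distinct eigenvalues for some $h \in H^p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may replace $r$ by its semisimplification. Let $\mathbf H$ be the identity component of the Zariski closure of $r(H)$. It is reductive and normalised by $r(G_F)$. It is also the identity component of the closure of $r(H^p)$, since a connected reductive group of exponent $p$ is trivial.

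Suppose $\mathbf H$ is scalar. The group $G_F / H$ has an open central subgroup. So the identity component of the closure of $r(G_F)$ is central, and acts by scalars on each constituent of $r$. In characteristic $0$ this forces repeated Hodge--Tate weights. In characteristic $p$, the determinant of each constituent has finite order on inertia groups, hence finite order. Then $r$ has finite image and its trace is $k$-valued. Thus $\mathbf H$ is not scalar.

Suppose $r$ is absolutely irreducible. By hypothesis (1) and (a), $\rhobar \oplus \rhobar'$ has non-solvable image, has no self-twist, and is not isomorphic to a twist of its dual. Hence $r$ is primitive and not essentially self-dual. In particular it is not projectively a tensor product of two planes. By Clifford's theorem $\mathbf H$ is irreducible, and its derived group preserves no non-zero bilinear form. That group is therefore $\SL_4$. Both assertions follow in this case.

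Otherwise $\mathbf H \subset \GL_2 \times \GL_2$, and each projection of $\mathbf H$ is scalar or contains $\SL_2$. The image of $\mathbf H$ in $\PGL_2 \times \PGL_2$ is not the graph of an isogeny. If it were, the two projective constituents of $r$ would have the same kernel, contrary to hypothesis (1). So $\mathbf H$ contains one of the factors $\SL_2$, or a non-scalar torus of block scalars. In each case the eigenvalues of one block can be moved away from those of the other.
\end{proof}

\subsection{Auxiliary primes}\label{subsec_primes}

Fix $N \geq 1$. We use places $v$ of $F^+$ outside $S$ which split in $F$ and have $q_v \equiv 1 \bmod p^N$, and at which $\rhobar(\Frob_v)$ and $\rhobar'(\Frob_v)$ are regular semisimple. Call $v$ \emph{regular} if these two matrices have no common eigenvalue, and \emph{special} if they have exactly one. At a special place, $H^1(F_v, A^\pm) = \Hom(G_{F_v}, k)$. This has coordinates $\varphi_v, \tau_v$, given by evaluation at a Frobenius lift and at a generator of tame inertia. We use the same two elements for both signs.

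Given special places $v_1, \dots, v_j$, let $V_j^\pm$ be the Selmer group of $A^\pm$ with no condition at these places. Let $W_j^\pm$ be the dual Selmer group, also with no condition at these places. Let $e_j^\pm$ be the dimension of the subspace of $W_j^\pm$ of classes which are trivial at $v_1, \dots, v_j$. The Greenberg--Wiles formula gives
\begin{equation}\label{eq_GW}
\dim V_j^\pm = d + j + e_j^\pm.
\end{equation}

\begin{lemma}\label{lem_chain}
There are special places $v_1, \dots, v_s$, with $s$ independent of $N$ and $e_s^\pm = 0$, and for each sign there are linearly independent forms $z_0^\pm, \dots, z_s^\pm$ on $V_s^\pm$, such that for $1 \leq i \leq s$:
\begin{enumerate}
\item $z_{i-1}^\pm, z_i^\pm$ span the same plane as $\varphi_{v_i}, \tau_{v_i}$.
\item Written as combinations of $\varphi_{v_i}$ and $\tau_{v_i}$, the forms $z_i^+$ and $z_i^-$ define different points of $\mathbb P^1(k)$.
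\end{enumerate}
\end{lemma}
\begin{proof}
There is $\gamma \in G_{F(\zeta_{p^\infty})}$ with $\rhobar(\gamma) = t \beta_1$ and $\rhobar'(\gamma) = t^{-1} \beta_2$, where $t$ and $\beta_1, \beta_2 \in \SL_2$ have order $3$. These two matrices have exactly one common eigenvalue.

We claim that, given $v_1, \dots, v_j$, we can choose a special place $v$ so that the four forms $\varphi_v$ on $V_j^\pm$ and $W_j^\pm$ are arbitrary. The inertia group at $q_0$ has central image in $G_F / H$, and acts on $A^\pm$ and $A^\pm(1)$ by the scalars $t^{\pm 2}$, for $t \in \mu_m$. So restriction of classes to $H$ is injective. By the choice of $m$ and $k$, these four modules are simple and pairwise non-isomorphic as $\F_p[G_F]$-modules, with endomorphism field $k$. Hence cocycles representing bases of the four spaces take arbitrary simultaneous values on $H$. The claim follows from the Chebotarev theorem applied to $\gamma H$.

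Start with any non-zero forms $z_0^\pm$. Suppose $v_1, \dots, v_j$ have been chosen. Fix a sign and omit it from the notation. There are two ways to continue.

\emph{One place.} Take $\varphi_{v_{j+1}}$ to be $z_j$ on $V_j$ and $0$ on $W_j$. By Poitou--Tate duality $V_{j+1} = V_j \oplus k \kappa$, where $\kappa$ is trivial at $v_1, \dots, v_j$ and $\tau_{v_{j+1}}(\kappa) = 1$. Extend $z_0, \dots, z_j$ by zero on $\kappa$. Then $z_j = \varphi_{v_{j+1}} - \varphi_{v_{j+1}}(\kappa) \tau_{v_{j+1}}$, and $z_{j+1}$ may be any combination of $\varphi_{v_{j+1}}, \tau_{v_{j+1}}$ not proportional to $z_j$. We have $e_{j+1} = e_j$.

\emph{Two places.} Suppose $e_j > 0$. By \eqref{eq_GW} there is a form $z$ on $V_j$ independent of $z_0, \dots, z_j$. Take $\varphi_{v_{j+1}}$ and $\varphi_{v_{j+2}}$ to be $z_j$ and $z$ on $V_j$. On $W_j$ take them to be equal, and non-zero on some class which is trivial at $v_1, \dots, v_j$. Then $e_{j+2} = e_j - 1$. By duality and \eqref{eq_GW}, $V_{j+2} = V_j \oplus k \kappa$, where $\kappa$ is trivial at $v_1, \dots, v_j$ and ramified at both new places. Extend the old forms and $z$ by zero on $\kappa$. Put $z_{j+1} = \tau_{v_{j+1}}$, which is proportional to $\tau_{v_{j+2}}$, and put $z_{j+2} = z$.

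As long as $e_j^+ + e_j^- > 0$, add two places, using the second construction for one sign and the first construction twice for the other. The freedom in the first construction lets us arrange (2). The process stops at $s = 2(e_0^+ + e_0^-)$.
\end{proof}

Let $T$ be the set of places of $F$ above $S - \{ p \}$. We add to $v_1, \dots, v_s$ a bounded number of regular places, so as to kill the dual Selmer group of $\ad \rhobar$ over $F$ which has no condition at $T$ or above $v_1, \dots, v_s$. This is the usual Taylor--Wiles argument. Restriction to $H$ is injective by (a), and a regular semisimple element of $\SL_2(\F_p)$ has non-zero coinvariants on both constituents of $\ad \rhobar$. Multiplying by inertia at $q_0$ separates the eigenvalues of the two blocks. Call the resulting set of places $Q_N$.

\begin{remark}\label{rmk_disc}
Given $r$ as in Lemma \ref{lem_image}, we can arrange that the discriminants of the $r(\Frob_v)$, for $v \in Q_N$, have valuation bounded independently of $N$. Indeed, the conditions on a Frobenius element are unchanged when it is multiplied by an element of $H^p$, since all the cocycles involved vanish there. The bound follows from Lemma \ref{lem_image}(2) and compactness in $\gamma$.
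\end{remark}

Let $R^\loc$ be the completed tensor product of the universal lifting rings of the $\rhobar|_{G_{F_v}}$, for $v \in T$. It is $\cO$-flat and equidimensional of dimension $1 + 4|T|$, by \cite[Theorem 2.5]{Sho}. By (b), $r|_{G_{F_v}}$ has a canonical summand lifting $\rhobar|_{G_{F_v}}$, which is defined over $R_{Q, 0}$. Adjoining $4|T|$ framing variables of degree $0$ for these summands gives a graded $R^\loc$-algebra $R_Q^\square$.

Fix a non-principal ultrafilter $\mathfrak F$ on the set of $N$. We may assume that $|Q_N|$ is constant, and we denote it by $|Q|$. Put
\[ R_\infty = \varprojlim_n \prod\nolimits_{\mathfrak F} R_{Q_N}^\square / \m^n. \]

\begin{proposition}\label{prop_P}
The ring $R_\infty$ is a quotient of a completed graded local $R^\loc$-algebra $P$ with the following properties:
\begin{enumerate}
\item $P$ is flat over $R^\loc$, and $P / \fq P$ is a domain for every prime $\fq$ of $R^\loc$. The ring $P_0 / \m_{R^\loc} P_0$ has dimension $4|Q|$.
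\item $P_0 / P_1 P_{-1}$ is a power series ring over $R^\loc$ in $4|Q| + 1 - 2d$ variables.
\item Let $\fz$ be the prime $\m_{R^\loc} P_0 + P_1 P_{-1}$ of $P_0$. Each of the $P_0$-modules $P_{\pm 1}$ has $d + s$ generators, which satisfy $s$ relations that are independent over the fraction field of $P_0 / \fz$.
\end{enumerate}
\end{proposition}
\begin{proof}
The tangent space of $R_{Q_N}^\square$ over $R^\loc$ is $V^0 \oplus V_s^+ \oplus V_s^-$. The Greenberg--Wiles formula for $\ad \rhobar$ gives
\[ \dim V^0 = 1 + 2d - 4d + 4|Q|. \]
The terms come from $H^0$, from $p$, from $\infty$, and from $Q_N$. So $R_\infty$ is a quotient of a power series ring $R^\loc \llbracket X \rrbracket$ in $4|Q| + 1 + 2s$ homogeneous variables.

At $v_i$, the Frobenius lift and the tame generator commute over $R_\infty$, because $q_{v_i} \to 1$. They preserve the rank $2$ summand belonging to the repeated eigenvalue. Choose a homogeneous basis of this summand. For each of the two matrices, record the difference $u$ of the diagonal entries and the off-diagonal entries $x$, $y$. Commutativity says that the $2 \times 2$ minors of
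\begin{equation}\label{eq_minors}
\begin{pmatrix} u_{\varphi, i} & x_{\varphi, i} & y_{\varphi, i} \\ u_{\tau, i} & x_{\tau, i} & y_{\tau, i} \end{pmatrix}
\end{equation}
vanish. Lift the entries homogeneously to $R^\loc \llbracket X \rrbracket$, and let $P$ be the quotient by these minors for all $i$. Then (2) is clear.

Modulo $\m_{R^\loc}$, the linear parts of the second and third columns are $(\varphi_{v_i}, \tau_{v_i})$ on $V_s^+$ and on $V_s^-$. The linear parts of the $2s$ entries $u$ are independent, because our choice of regular places makes $V^0$ surject onto the local cohomology above the $v_i$. Let $C$ be the cone cut out by the minors of the linear parts. We show that $C$ is geometrically integral of codimension $2s$.

The cone $C$ is the union, over $\lambda \in (\mathbb P^1)^s$, of the linear spaces $C_\lambda$ on which the combination $\lambda_i$ of the two rows of \eqref{eq_minors} vanishes for every $i$. Let $s - e^\pm(\lambda)$ be the rank of the resulting $s$ equations on $V_s^\pm$. Then $C_\lambda$ has codimension $3s - e^+(\lambda) - e^-(\lambda)$.

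The $i$th equation on $V_s^\pm$ is a non-zero combination of $z_{i-1}^\pm$ and $z_i^\pm$. Call it degenerate if it involves only one of them. A minimal linear dependence occupies an interval $[i, i']$, where the $i$th equation is $z_i^\pm$, the $i'$th is $z_{i'-1}^\pm$, and those between are non-degenerate. These intervals are disjoint. Let $\Sigma$ be the set of indices which are degenerate for at least one sign, and suppose $\Sigma \neq \emptyset$. Then $e^\pm(\lambda) \leq |\Sigma| / 2$, and equality requires the $i$th equation to be $z_i^\pm$ for $i = \min \Sigma$. By Lemma \ref{lem_chain}(2), this cannot happen for both signs. Hence
\[ e^+(\lambda) + e^-(\lambda) < |\Sigma|. \]
The $\lambda$ with a given $\Sigma$ have codimension $|\Sigma|$. So those with $\Sigma \neq \emptyset$ sweep out a set of codimension greater than $2s$. Every component of $C$ has codimension at most $2s$, by the bound for determinantal ideals. Thus $C$ is irreducible of codimension $2s$.

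It follows that the tensor product of the $s$ Hilbert--Burch complexes resolves the coordinate ring of $C$, and that $C$ is Cohen--Macaulay. It is smooth at a point with $x = y = 0$ and $u$ generic, since there $e^\pm = 0$. So $C$ is geometrically integral. The vanishing of $e^\pm$ for generic $u$ also proves (3), on taking leading terms of the minors of degree $\pm 1$.

The corresponding complex over $R^\loc \llbracket X \rrbracket$ is a resolution modulo $\m_{R^\loc}$, since its associated graded complex is one. Hence $P$ is flat over $R^\loc$, and its closed fibre has tangent cone $C$. That fibre is a domain of dimension $4|Q| + 1$ with non-zero elements of degrees $1$ and $-1$, so its degree $0$ part has dimension $4|Q|$. Finally, embed $R^\loc / \fq$ in a complete discrete valuation ring $\fo'$ dominating it. As $P$ is topologically free over $R^\loc$, the ring $P / \fq P$ embeds in $P \widehat\otimes \fo'$. This last ring is $\fo'$-flat with integral special fibre, so it is a domain.
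\end{proof}

\subsection{Patching}

Let $\Delta_N = \prod_{v \in Q_N} k(v)^\times(p)^4$, and let $\delta_{v, 1}, \dots, \delta_{v, 4}$ be the generators corresponding to the tame generator at $v$. A \emph{Taylor--Wiles system} is a sequence of non-zero $R_{Q_N, 0}[\Delta_N]$-modules $M_N$, finite free over $\cO[\Delta_N]$, on which the characteristic polynomial of the tame generator at $v$ acts as $\prod_i (X - \delta_{v, i})$. We do not assume that their ranks are bounded. In our applications, the level at $v \in Q_N$ is the kernel of the map from the Iwahori subgroup to $k(v)^\times(p)^4$. The last condition is then local-global compatibility.

Let $S_\infty$ be the power series ring over $\cO \llbracket \Z_p^{4|Q|} \rrbracket$ in the framing variables. Its dimension is
\[ D = 1 + 4|T| + 4|Q|. \]
Let $M_N^\square$ be $M_N$ with the framing variables adjoined, and put
\[ \cR = \prod\nolimits_{\mathfrak F} R_{Q_N, 0}^\square, \qquad M_\infty = \varprojlim_n \prod\nolimits_{\mathfrak F} M_N^\square / \m_{S_\infty}^n. \]
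The ring $\cR$ is local, its maximal ideal is finitely generated, and $\cR / \bigcap_n \m^n = R_{\infty, 0}$. It acts on $M_\infty$, and $M_\infty / \m^n = \prod_{\mathfrak F} M_N^\square / \m^n$ is a non-zero $P_0$-module.

\begin{lemma}\label{lem_depth}
If a finite sequence $\underline a$ generates an ideal of $\cR$ containing a power of $\m$, then the Koszul cohomology $H^i(\underline a; M_\infty)$ vanishes for $i < D$.
\end{lemma}
\begin{proof}
The module $M_\infty$ is flat over $S_\infty$, since each $M_\infty / \m_{S_\infty}^n$ is flat over $S_\infty / \m_{S_\infty}^n$. A system of parameters of $S_\infty$ is given by $\varpi$, the framing variables, and, for each $v$, the elementary symmetric functions in the $\delta_{v, i} - 1$. These act as elements of $\m \subset \cR$. So $(\underline a)$ contains an $M_\infty$-regular sequence of length $D$.
\end{proof}

This proof also applies if the $R_{Q_N, 0}$ are replaced by any local rings of bounded embedding dimension.

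Suppose now that $R^\loc$ acts through a quotient $B$, all of whose irreducible components have characteristic $0$ and dimension $1 + 4|T|$. Put $P_B = P_0 \otimes_{R^\loc} B$. By Proposition \ref{prop_P}(1), $P_B$ is equidimensional of dimension $D$. The components of $P_B$ and of $P_B / \varpi$ correspond to those of $B$ and of $B / \varpi$.

Choose a finite map $\Lambda = \cO \llbracket t_2, \dots, t_D \rrbracket \to P_B$, and lift the $t_i$ to $\cR$. By Lemma \ref{lem_depth}, the higher Koszul homology of $\varpi, t_2, \dots, t_D$ on $M_\infty$ vanishes. So $M_\infty / \m_\Lambda^n$ is free over $\Lambda / \m_\Lambda^n$, by the local criterion for flatness. Therefore the $P_B$-module $\widehat M = \varprojlim M_\infty / \m^n$ is the completion of a non-zero free $\Lambda$-module, and
\[ \Hom_{P_B}(\widehat M, \Hom_\Lambda(P_B, \Lambda)) = \Hom_\Lambda(\widehat M, \Lambda) \neq 0. \]
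Let $\supp M \subset \Spec P_B$ be the union of the supports of the images of these $P_B$-linear maps.

\begin{proposition}\label{prop_support}
The set $\supp M$ is a non-empty union of irreducible components of $\Spec P_B$. If $\fq \in \supp M$, then no element of $P_0 - \fq$ annihilates $M_\infty / (\fq + \m^n)$ for all $n$.
\end{proposition}
\begin{proof}
The images are finite and torsion-free over $\Lambda$, which gives the first assertion. If $\fq \in \supp M$, then $\widehat M$ has a finitely generated quotient $M'$ with $M'_\fq \neq 0$. By Krull's theorem, an element as in the statement would annihilate $M' / \fq M'$. This contradicts Nakayama's lemma.
\end{proof}

\section{Lifting representations}\label{sec_lifting}

In this section we show that $\rbar$ has an automorphic lift over $K$. We first prove an automorphy lifting theorem.

\begin{theorem}\label{thm_ALT}
Let $F \neq K$ be admissible, and suppose that every place of $F^+$ above $S$ splits in $F$. Let $T_1 \subset T$ be the set of places not above $q_0$. Suppose that $q_v \equiv 1 \bmod p$ and that $\rhobar|_{G_{F_v}}$ is scalar and unramified for $v \in T_1$. Suppose given:
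\begin{enumerate}
\item An $\iota$-ordinary RACSDC representation $\Pi$ of $\GL_4(\A_F)$ such that $r_\iota(\Pi)$ comes from $R_\emptyset$ and is unipotently ramified at $T_1$.
\item A point $\xi : R_\emptyset \to \fo$ such that $r_\xi$ is as in Lemma \ref{lem_image} and is unipotently ramified at $T_1$.
\end{enumerate}
Then $\fo$ has characteristic $0$, and $r_\xi|_{G_F}$ is irreducible and is attached to an $\iota$-ordinary RACSDC representation.
\end{theorem}
\begin{proof}
The extension $F / F^+$ is unramified at all finite places. So there is a definite unitary group in four variables which is quasi-split at all finite places, and $\Pi$ descends to it \cite{Lab}. We use its ordinary algebraic modular forms \cite{Ger} of the weight corresponding to $(h_i)$, localised at $\rbar$. The level is pro-$v$ Iwahori at the places $v$ above $p$ and $q_0$, and Iwahori at $T_1$. At $p$ we localise further so that the residual characters occur in the order (Ord). At $T_1$ we use one of the two characters $(1, 1, 1, 1)$ and $(\chi, \chi^{-1}, \chi, \chi^{-1})$ of the Iwahori subgroup, where $\chi$ has order $p$. We localise for the operators of the diagonal torus there, so that the first two characters belong to the summand lifting $\rhobar$.

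Choose the $Q_N$ as in Remark \ref{rmk_disc} for $r_\xi$. We obtain Taylor--Wiles systems $M^1$ and $M^\chi$, which agree modulo $\varpi$. The ring $R^\loc$ acts on them through the quotients $B^1$ and $B^\chi$ which fix the characteristic polynomials of inertia at $T_1$. The lifting rings above $q_0$ are formally smooth. By \cite[Proposition 3.1]{Tay} and \cite[Lemma 3.3]{BLGHT}, the components of $B^1$ and $B^\chi$ have characteristic $0$ and dimension $1 + 4|T|$. Moreover, $\Spec B^\chi$ is irreducible, $B^1 / \varpi = B^\chi / \varpi$, and each generic point of this special fibre lies on a unique component of $\Spec B^1$.

We now adapt Taylor's argument, using the same $\Lambda$ for both systems. By Proposition \ref{prop_support}, $\widehat M^\chi$ has a finitely generated quotient with full support. Let $\fq$ be a generic point of $\Spec P_{B^1} / \varpi$. There is then a map
\[ \widehat M^1 / \varpi = \widehat M^\chi / \varpi \longrightarrow \Hom_\Lambda(P_{B^1}, \Lambda / \varpi) \]
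whose image is non-zero at $\fq$. The corresponding map $\widehat M^1 \to \Lambda / \varpi$ lifts to $\Lambda$, because $\widehat M^1$ is a completed free module. Hence $\fq \in \supp M^1$. It follows that $\supp M^1 = \Spec P_{B^1}$. In particular, it contains the kernel $\fq_\xi$ of the map $P_0 \to \fo$ defined by $\xi$.

It remains to remove $Q_N$ from the level. Let $M_\emptyset$ be the module $M^1$ without auxiliary level. Suppose that some $a \in R_{\emptyset, 0}$ annihilates $M_\emptyset$ and has $\xi(a) \neq 0$. The $\Delta_N$-coinvariants of $M_N^1$ are the forms of Iwahori level at $Q_N$. Modulo $p^N$, the Iwahori--Hecke algebra at $v \in Q_N$ is $(\cO / p^N)[X_1^{\pm 1}, \dots, X_4^{\pm 1}] \rtimes S_4$, and $\sum_{w \in S_4} w$ maps into the forms of hyperspecial level at $v$. The two-sided ideal generated by $\sum_w w$ contains
\[ \sum_w \prod_{i < j} (X_i - X_{w(j)}) \, w = \prod_{i < j} (X_i - X_j). \]
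The square of this element acts as the discriminant $\mathrm{disc}_v$ of a Frobenius lift. So if $a_N \in R_{Q_N, 0}$ lifts $a$, then $b_N = a_N \prod_{v \in Q_N} \mathrm{disc}_v$ annihilates the coinvariants modulo $p^N$.

On $M_N^1 / \ker \xi$, the elementary symmetric functions in the $\delta_{v, i} - 1$ vanish. So a bounded power of the augmentation ideal of $\cO[\Delta_N]$ vanishes there too. Hence a bounded power of $b_N$ annihilates $M_N^1 / (\ker \xi, p^N)$. The valuations of the $\xi(b_N)$ are bounded. In the limit we get an element outside $\fq_\xi$ which annihilates every $M_\infty^1 / (\fq_\xi + \m^n)$, contradicting Proposition \ref{prop_support}.

Thus $\xi$ lies in the support of the finite $\cO$-module $M_\emptyset$. Since the trace of $r_\xi$ is not $k$-valued, $\fo$ has characteristic $0$. The conclusion follows from base change \cite{Lab} and Lemma \ref{lem_cuspidal}.
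\end{proof}

Let $\widetilde X$ be a locally symmetric space of neat level for the quasi-split group $U(2, 2)$ attached to $F / F^+$. It has complex dimension $4d$. We write $V$ for the usual integral local system whose weight corresponds to $(h_i)$. Since $\rbar$ is decomposed generic, the theorem of Caraiani and Scholze \cite{CS}, in the form due to Koshikawa \cite{Kos} (which allows $F^+ = \Q$), gives
\begin{equation}\label{eq_vanishing}
H^i(\widetilde X, V / \varpi)_{\rbar} = 0 \ \text{ for } i < 4d, \qquad H_c^i(\widetilde X, V / \varpi)_{\rbar} = 0 \ \text{ for } i > 4d.
\end{equation}

\begin{proposition}\label{prop_residual}
For $F = L$, there is an $\iota$-ordinary RACSDC representation $\Pi$ such that $r_\iota(\Pi)$ comes from $R_\emptyset$.
\end{proposition}
\begin{proof}
We use the computation of ordinary boundary cohomology in \cite[\S 5.4]{ACC}. Let $X$ be the space for $\GL_2 / L$, of pro-$p$ Iwahori level at $p$. Let $w$ be a choice of shuffle of two ordered pairs at each place above $\mathfrak p$. Then $H^{i - l(w)}(X, V_w)^{\mathrm{ord}}_{\rhobar}$ is a Hecke subquotient of $H^i(\partial \widetilde X, V)^{\mathrm{ord}}_{\rbar}$, where $V_w$ is the corresponding Kostant weight, and where the ordinary eigenvalues are shuffled by $w$. The shuffle in (Ord) has two inversions, so $l(w) = 2d$.

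Let $\mathfrak n$ be the maximal ideal of the ordinary Hecke algebra determined by $\pi$. We claim that $H^{2d}(X, V_w)_{\mathfrak n} \neq 0$. It is enough to prove this before the twist at $q_0$, since twisting only requires passage to a cover of degree prime to $p$.

As in \emph{loc.\ cit.}, choose the level away from $p$ so that each component of $X$ is a product $X^1 \times (S^1)^{d - 1}$, with the second projection given by the determinant. The central character of $V_w$ is parallel, so $V_w$ comes from $X^1$. Cup product with the classes of the torus commutes with Hecke operators. The cohomology is obtained by tensoring the exterior algebra on these classes with its quotient $E^*$ by their action, and $E^*$ is the cohomology of the spaces $X^1$.

In weight $0$, $\pi$ contributes to $E^j$ for $d \leq j \leq 2d$. So $E^{d + 1}(k)_{\mathfrak n} \neq 0$. Ordinary cohomology modulo $\varpi$ is independent of the weight. Hence $E^{d + 1}(V_w)_{\mathfrak n}$ or $E^{d + 2}(V_w)_{\mathfrak n}$ is non-zero. As $d \geq 2$, multiplying by $d - 1$ or $d - 2$ classes of the torus proves the claim.

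By \eqref{eq_vanishing}, $H^{4d}(\widetilde X, V)_{\rbar}$ is torsion-free and surjects onto $H^{4d}(\partial \widetilde X, V)_{\rbar}$. It therefore contains an ordinary eigensystem of characteristic $0$ with the required residual characters. However $\{ 0, 1, 3, 7 \}$ is divided into two pairs, their gaps differ. So the weight is CTG in the sense of \cite[Definition 4.3.4]{ACC}, and the eigensystem is cuspidal by \cite[Theorem 2.4.11]{ACC}. We take $\Pi$ to be its base change \cite{Shi} and apply Lemma \ref{lem_cuspidal}.
\end{proof}

\begin{proposition}\label{prop_lift}
The conclusion of Proposition \ref{prop_residual} also holds for $F = K$.
\end{proposition}
\begin{proof}
Let $R = R_\emptyset$ for $F = K$. We have $h^0(G_\Q, \ad \rbar) = 1$ and $h^0(G_\Q, \ad \rbar(1)) = 0$, and the contributions of $p$ and $\infty$ to the Euler characteristic cancel. So the usual obstruction theory presents $R$ as a quotient of $\cO \llbracket X_1, \dots, X_g \rrbracket$ by at most $g - 1$ equations. By Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}, the punctured spectrum of $R$ is connected.

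On the other hand, $\Spec R / \m_{R_0} R$ is the union of its closed subsets $R_1 = 0$ and $R_{-1} = 0$, and these meet only at the closed point. Each has positive dimension. Indeed, $V_0^\pm \neq 0$ by \eqref{eq_GW}, and a non-zero class gives a block triangular lifting over $k \llbracket t \rrbracket$. So $R$ has a one-dimensional prime which does not contain $\m_{R_0}$. Normalising the quotient gives a point $\xi : R \to \fo$, and $r_\xi$ satisfies the assumptions of Lemma \ref{lem_image} over every admissible field.

By \cite[Lemma 4.1.2]{CHT}, choose a solvable CM extension $F / L$, split above $p$ and $q_0$, over which $\rhobar$, $r_\xi$ and the representation of Proposition \ref{prop_residual} satisfy the local hypotheses of Theorem \ref{thm_ALT}. The local degrees that are needed involve only primes dividing $p(p - 1)$ or the order of the image of the untwisted $\rhobar$. Thus $F$ can be taken admissible.

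Theorem \ref{thm_ALT} shows that $r_\xi|_{G_F}$ has characteristic $0$ and is irreducible and automorphic. Descent holds for $F / L$ and for $L / K$, so $r_\xi|_{G_K}$ is automorphic. The representation obtained is $\iota$-ordinary, since its base change is.
\end{proof}

\section{Descent of residual automorphy}\label{sec_descent}

In this section we prove Theorem \ref{thm_descent}. We take $F = K$, so $d = 1$. We assume for contradiction that $\rhobar$ is not automorphic. Then neither is $\rhobar'$.

Under this assumption $H^*(\partial \widetilde X, k)_{\rbar} = 0$ at every level. Indeed, an eigensystem on the Siegel stratum has Galois representation $\rhobar_1 \oplus \rhobar_1'$ with $\rhobar_1$ automorphic, and those on the other strata have a one-dimensional constituent; see \cite{Sch15} and the proof of \cite[Theorem 2.4.2]{ACC}. By \eqref{eq_vanishing}, the localised cohomology of $V / \varpi$ is then concentrated in degree $4$.

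So $H^4(\widetilde X, V)_{\rbar}$ is torsion-free, and at auxiliary level $Q_N$ it is free over $\cO[\Delta_N]$. It is interior cohomology, so it comes from the discrete spectrum. By \cite{Shi} and Lemma \ref{lem_cuspidal}, its eigensystems belong to RACSDC representations $\Pi$. The same holds if $V$ is twisted by a character of $p$-power order of the level subgroup at $p$.

\subsection{Three modules}

Let $M_N$ be the ordinary part of $H^4(\widetilde X, V)_{\rbar}$, at pro-$p$ Iwahori level at $p$ and auxiliary level $Q_N$, localised so that the residual characters occur in the order (Ord). The representation of Proposition \ref{prop_lift} descends to a generic cuspidal representation of $U(2, 2)$, compatibly at all places \cite{GRS, KK}. This descent is cohomological by \cite{SR}. So $M_N \neq 0$ for a suitable fixed level at $S - \{ p \}$, and the $M_N$ form a Taylor--Wiles system.

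We define a second system using the parabolic subgroup of $\GL_4(\Q_p)$ of type $(2, 1, 1)$. Let $U_p$ be the group of $g \in \GL_4(\Z_p)$ which are upper unipotent modulo $p$ and lie in this parabolic modulo $p^2$. Let $\psi(g) = \zeta_p^{\,g_{12} + g_{21} / p}$. This is a character of $U_p$. Consider $H^4(\widetilde X, V \otimes \psi)_{\rbar}$ at level $U_p$, with its normalised Hecke operators for the centre of the Levi subgroup. Let $M_N^\flat$ be its localisation at the unit eigenvalues corresponding to $(\chi_1 \chi_1', \chi_2', \chi_2)$. We have $\psi \equiv 1 \bmod \varpi$, and ordinary parts do not depend on the depth of the lower triangular part of the level. Hence
\begin{equation}\label{eq_summand}
M_N / \varpi \text{ is a direct summand of } M_N^\flat / \varpi,
\end{equation}
compatibly with the Hecke operators away from $p$.

The restriction of $\psi$ to the $\GL_2$ block is an affine generic character, and such a character occurs only in simple supercuspidal representations. So if $\Pi$ contributes to $M_N^\flat$, then $\Pi_{\mathfrak p}$ has cuspidal support of type $(2, 1, 1)$. The condition on eigenvalues says that the Newton and Hodge polygons of $r_\iota(\Pi)|_{G_{K_{\mathfrak p}}}$ meet at $2$ and at $3$. By weak admissibility, this representation has a filtration with pieces of ranks $2, 1, 1$. The last two pieces are as in (Ord). The first lifts $\chi_1 \oplus \chi_1'$, and is potentially crystalline with weights $h_1, h_2$ and with one of finitely many supercuspidal types. That piece is irreducible, so $r_\iota(\Pi)$ is irreducible.

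Let $R_Q^\flat$ be defined in the same way as $R_Q$, but requiring only a filtration with pieces of ranks $2, 1, 1$, the last two as in (Ord). It is graded and surjects onto $R_Q$, and $R_{Q_N, 0}^\flat$ acts on $M_N^\flat$. Let $\mathfrak a \subset R_{Q, 0}^\flat$ be the degree $0$ part of the ideal which imposes the above potentially crystalline condition \cite{Kis} on the first piece. Then $\mathfrak a$ annihilates $M_N^\flat$. Both $\mathfrak a$ and $I^\flat = R_{Q, 1}^\flat R_{Q, -1}^\flat$ have a bounded number of generators. We define $\cR^\flat$ and $M_\infty^\flat$ as before, and put $\cR_1^\flat = \prod_{\mathfrak F} R_{Q_N, 1}^{\flat, \square}$.

\begin{lemma}\label{lem_flat}
\begin{enumerate}
\item There are $t_1, \dots, t_{D - 2} \in \m \subset \cR^\flat$ such that $I^\flat + \mathfrak a + (\underline t)$ contains a power of $\m$.
\item There are $x \in \cR_1^\flat$ and $f \in \cR^\flat$ such that $f \cR_1^\flat \subset x \cR^\flat$, and such that the image of $f$ in $R_{\infty, 0}$ is also the image of an element of $P_0 - \fz$.
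\end{enumerate}
\end{lemma}
\begin{proof}
(1) Modulo $R_{Q, \pm 1}^\flat$, the first piece is a sum of two characters. Consider the locus in the potentially crystalline lifting ring where this is so. It has no point of characteristic $0$, because the type is supercuspidal.

At a point of this locus with values in $k' \llbracket t \rrbracket$, the representation has finite height over a finite extension of $\Q_p$, by \cite{Kis}. So do the two characters. A Breuil--Kisin module of rank one and finite height over $k' \llbracket t, u \rrbracket$ has Frobenius equal to a unit times a power of $u$. Both characters therefore have finite order on inertia, and so are constant on inertia.

These statements concern one Noetherian local ring, so they hold up to nilpotents uniformly in $N$. Hence the separated quotient of $\cR^\flat / (I^\flat + \mathfrak a)$ is, modulo nilpotents, a quotient of $P_0 / (P_1 P_{-1}, \varpi)$. By Proposition \ref{prop_P}(2), this last ring has dimension $D - 2$.

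(2) We first note that
\begin{equation}\label{eq_same}
R_{Q, 1}^\flat \otimes_{R_{Q, 0}^\flat} R_Q^\red \ \cong\ R_{Q, 1} \otimes_{R_{Q, 0}} R_Q^\red.
\end{equation}
Indeed, over the square-zero extension of $R_Q^\red$ by the left hand side, $r$ has a subrepresentation lifting $\rhobar$. Its intersection with the first piece is a line lifting $\chi_1$, so (Ord) holds over this ring.

Now take the $s + 1$ generators and the $s$ relations of Proposition \ref{prop_P}(3). They can be realised exactly in $R_{Q_N, 1}^\square$, after changing the coefficients by amounts which tend to $0$ along $\mathfrak F$. By \eqref{eq_same} and Nakayama's lemma, they lift to generators and relations for $R_{Q_N, 1}^{\flat, \square}$, with the same coefficients on the reducible locus. Let $f$ be a maximal minor which is non-zero modulo $\fz$, and let $x$ be the generator whose column it omits. Cramer's rule gives the result.
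\end{proof}

\subsection{The Galois action}

The space $\widetilde X$ is the set of complex points of a Shimura variety of abelian type over $K$. So $G_K$ acts on $M_N$ and $M_N^\flat$, compatibly with \eqref{eq_summand}. The product of this variety with a zero-dimensional Shimura variety is of PEL type \cite{RSZ}. The congruence relation of \cite{Wed} therefore applies at almost all split primes. We twist the action by fixed powers of $\epsilon$ and $\det r$, which depend only on conventions. The relation then says that every $g \in G_K$ satisfies the characteristic polynomial of $\wedge^2 r(g)$.

Let $M_N^+$ and $M_N^0$ be the summands of $M_N$ on which $\delta$ has the eigenvalues belonging to $e_1 \wedge e_2$ and to $e_1 \wedge e_3$.

\begin{lemma}\label{lem_operators}
The modules $M_N^+$ and $M_N^0$ form Taylor--Wiles systems. There are $R_{Q_N, 0}[\Delta_N]$-linear maps
\[ R_{Q_N, 1} \otimes M_N^0 \to M_N^+, \qquad R_{Q_N, -1} \otimes M_N^+ \to M_N^0, \]
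whose composites in either order are given by multiplication in $R_{Q_N}$. The same holds for $M_N^\flat$ and $R_{Q_N}^\flat$, compatibly with \eqref{eq_summand}.
\end{lemma}
\begin{proof}
We first show, by the method of \cite{Nek}, that the $\Pi$-part $E$ of $M_N \otimes \overline{\Q}_p$ is a multiple of $W = \wedge^2 r_\iota(\Pi)$. Let $\mathbf G$ be the Zariski closure of $G_K$ in $\GL(W) \times \GL(E)$. The congruence relation holds on $\mathbf G$, so the kernel $\mathbf N$ of $\mathbf G \to \GL(W)$ is unipotent. By Lemma \ref{lem_image}, $\mathbf G / \mathbf N$ is generated by $\SL_4 / \{ \pm 1 \}$ and scalars.

Choose a Levi subgroup of $\mathbf G$. Its weights on $E$ are among those on $W$, so $E$ is a multiple of $W$ as a representation of this subgroup. Every constituent of $W \otimes W^\vee$ has a zero weight. So if $\mathbf N \neq 1$, then a non-trivial element of $\mathbf N$ commutes with a semisimple element having distinct eigenvalues on $W$. Their product is not semisimple on $E$, but it satisfies a separable polynomial. This is absurd, so $\mathbf N = 1$.

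Write $R = R_{Q_N}$. We have shown that $R_0[G_K]$ acts on $M_N$ through its image $\mathcal A \subset M_6(R)$ under $\wedge^2 r$. The diagonal idempotents lie in the image of $\cO[\delta]$, and each cuts out one sixth of the rank of $M_N$. Since $\rhobar \otimes \rhobar'$ is absolutely irreducible, $\mathcal A$ contains the full middle block $M_4(R_0)$.

The entries of $\mathcal A$ in position $(e_1 \wedge e_2, e_1 \wedge e_3)$ therefore include all the minors $r_{1i} r_{2j} - r_{1j} r_{2i}$ with $i \leq 2 < j$. The upper left block of $r$ is invertible, so these minors generate the same $R_0$-module as the entries of the upper right block. That module is $R_1$. In the same way, the entries in the transposed position form $R_{-1}$. This gives the required maps. The proof for $M_N^\flat$ is identical.
\end{proof}

\subsection{Proof of Theorem \ref{thm_descent}}

Take $\underline t$, $x$ and $f$ from Lemma \ref{lem_flat}. Choose generators $a_1, \dots, a_\nu$ of $I^\flat + \mathfrak a$, each lying in $I^\flat$ or in $\mathfrak a$. For $n \geq 1$, put
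\[ \mathcal C = \big[ M_\infty^{\flat, 0} \xrightarrow{\ x\ } M_\infty^{\flat, +} \big] \otimes K_\bullet(t_1^n, \dots, t_{D - 2}^n). \]
The first factor lies in cohomological degrees $-1$ and $0$, and the Koszul complex lies in degrees $-(D - 2)$ to $0$. Thus
\[ H^0(\mathcal C) = M_\infty^{\flat, +} / (x M_\infty^{\flat, 0} + (\underline t^n) M_\infty^{\flat, +}). \]

Lemma \ref{lem_depth} applies to the sequence $(\underline a, \underline t^n)$. It shows that for either module $M$ in the first factor, the complex $K^\bullet(\underline a) \otimes K_\bullet(\underline t^n) \otimes M$ has no cohomology in degrees below $D - (D - 2) = 2$. Therefore
\[ H^0(K^\bullet(\underline a) \otimes \mathcal C) = 0. \]

On the other hand, each $f a_j$ is null-homotopic on $\mathcal C$. If $a_j \in \mathfrak a$, it acts as zero. If $a_j \in I^\flat$, then $f a_j = x y_j$ with $y_j$ of degree $-1$, and Lemma \ref{lem_operators} makes $y_j$ a homotopy. So the image of
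\[ H^0(K^\bullet(a_1, \dots, a_j) \otimes \mathcal C) \to H^0(K^\bullet(a_1, \dots, a_{j - 1}) \otimes \mathcal C), \]
which is the kernel of $a_j$, contains all multiples of $f$. By induction on $j$, the element $f^\nu$ annihilates $H^0(\mathcal C)$. The exponent $\nu$ does not depend on $n$. By \eqref{eq_summand}, we obtain
\[ f^\nu M_\infty^+ \subset x M_\infty^0 + (\varpi, \m^n) M_\infty^+ \quad \text{for all } n. \]

Now repeat the argument with the parabolic of type $(1, 1, 2)$. The supercuspidal block then lifts $\chi_2' \oplus \chi_2$. A lifting which has a subrepresentation lifting $\rhobar'$ has, inside this block, a line lifting $\chi_2'$. So \eqref{eq_same} holds in degree $-1$. We obtain $y$ of degree $-1$, an integer $\nu'$, and an element $f'$ coming from $P_0 - \fz$, such that
\[ f'^{\,\nu'} M_\infty^0 \subset y M_\infty^+ + (\varpi, \m^n) M_\infty^0 \quad \text{for all } n. \]

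Both $xy$ and $\varpi$ come from $\fz$. Hence $f^\nu f'^{\,\nu'}$ annihilates $M_\infty^+ / (\fz + \m^n)$ for all $n$. Apply Proposition \ref{prop_support} to $M^+$ with $B = R^\loc$. By Proposition \ref{prop_P}(1), every irreducible component of $\Spec P_0$ contains $\fz$. So $\fz \in \supp M^+$, and we have a contradiction. Thus $\rhobar$ is automorphic. \qed

\section{Modularity of mod $5$ representations}\label{sec_five}

We now prove Theorems \ref{thm_five} and \ref{thm_all_p}. Let $\sigma$ be as in either statement, and let $\rhobar$ be a linear lift of $\sigma$.

Since $\Delta \circ \sigma$ extends to $G_\Q$ and $K$ is imaginary, there is a real field $L_0^+$ of degree at most $2$ such that $\Delta \circ \sigma = \ebar \bmod (\F_p^\times)^2$ over $L_0 = K L_0^+$. The pair $(\sigma, \ebar^{-1})$ gives a homomorphism $G_{L_0} \to \GL_2(\F_p) / \{ \pm 1 \}$, and hence a geometrically connected twist $Y / L_0$ of the modular curve $Y(p)$. A point of $Y(L)$ with $j \neq 0, 1728$ gives an elliptic curve $E / L$ with $\Proj(\rhobar_{E, p}) \cong \sigma|_{G_L}$.

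\begin{lemma}\label{lem_local}
There is a finite unramified extension $\mathcal K / \Q_p(\zeta_p)$, containing the $p$-adic completions of $L_0$, with the following property. For each place of $L_0$ above $v | p$, the character $\chi_v|_{G_{\mathcal K}}$ is non-trivial, and a non-empty open subset of $Y(\mathcal K)$ consists of curves with good ordinary reduction whose ordinary characters have ratio $\chi_v$ modulo $p$.
\end{lemma}
\begin{proof}
Write $\chi_v = \ebar^{\,i} \mu_v$ with $\mu_v \neq 1$ unramified. Since $\Delta \circ \sigma$ extends to $G_\Q$, the values of $\mu_v$ and $\mu_{v^c}$ at Frobenius are both squares or both non-squares. Choose a large integer $e$ prime to $p - 1$. Let $\mathcal K$ have residue degree $e$ in the first case and $2e$ in the second. Our hypotheses ensure that $\chi_v|_{G_{\mathcal K}}$ is unramified and sends Frobenius to a square $\alpha^2 \neq 1$. Both $\Delta \circ \sigma$ and $\ebar$ are trivial over $\mathcal K$, so $\mathcal K$ contains the completions of $L_0$.

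By Deuring's theorem, there is an ordinary elliptic curve over the residue field whose unit root is $\alpha$ modulo $p$. Since $\alpha^2 \neq 1$, every extension between its two mod $p$ characters is finite flat. By Serre--Tate theory, every such extension occurs for some lift of the curve. Scaling the extension class, or the diagonal characters when it splits, lets us match the Weil pairings. The conditions obtained are open.
\end{proof}

The maximal solvable subextension of $L_0(\sigma, \sigma^c, \zeta_3) / \Q$ is multiquadratic, so it does not contain $\zeta_p$. We can therefore choose a prime $q \not\equiv 0, 1 \bmod p$ which splits completely in $L_0(\sigma, \sigma^c, \zeta_3)$, and which is large enough that $Y$ has points at all places above it.

We shall use the following theorem of Caraiani and Newton \cite[Corollary 6.1.1]{CN}. An elliptic curve $E$ over a CM field $L$ with $\zeta_5 \notin L$ is modular if $\rhobar_{E, 5}$ is decomposed generic and is absolutely irreducible on $G_{L(\zeta_5)}$.

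\begin{proof}[Proof of Theorem \ref{thm_five}]
For $p = 5$, the curve $Y$ is open in a conic. By \cite[Lemma 4.1.2]{CHT}, choose a solvable totally real Galois extension $L^+ / \Q$ containing $L_0^+$, with completions $\mathcal K$ at $5$, in which $q$ splits, and such that $L = K L^+$ splits the conic at every place. By the Hasse principle and weak approximation, there is a point of $Y(L)$ in the open sets of Lemma \ref{lem_local}. Let $E$ be the corresponding curve, twisted so as to have good reduction above $5$.

Hypothesis (1) of Theorem \ref{thm_descent} holds on taking commutators, because $L / K$ is solvable. Hypothesis (2) holds for the prime $q$, and hypothesis (3) holds by Lemma \ref{lem_local}. The primes with the same splitting behaviour as $q$ show that $\zeta_5 \notin L$ and that $\rhobar_{E, 5}$ is decomposed generic. So $E$ is modular. A twist of the associated representation by a character of order prime to $5$ satisfies hypothesis (4). Theorem \ref{thm_descent} now shows that $\sigma$ is automorphic.
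\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_all_p}]
We may assume $p \geq 7$. For each conjugacy class of $\GL_2(\F_5) / \{ \pm 1 \}$, the Weil bounds give a large prime split in $L_0$, and local points of $Y$ at all places above it, at which Frobenius acts on the $5$-torsion through that class.

Apply Moret-Bailly's theorem \cite[Proposition 3.1.1]{BLGGT} to $\mathrm{Res}_{L_0 / L_0^+} Y$. It gives a totally real Galois extension $L^+ / \Q$ containing $L_0^+$, linearly disjoint from $L_0(\sigma, \sigma^c)$ over $L_0^+$, with completions $\mathcal K$ at $p$, and in which $q$ and the auxiliary primes split. It also gives a point of $Y(L)$, where $L = K L^+$, close to all the chosen local points.

Let $E$ be the corresponding curve, twisted so as to have good reduction above $p$. The image of $\rhobar_{E, 5}$ meets every conjugacy class modulo $\pm 1$, so it surjects onto $\GL_2(\F_5) / \{ \pm 1 \}$. The class of the scalar $2$ shows that $\rhobar_{E, 5}$ is decomposed generic. Thus $E$ is modular. The hypotheses of Theorem \ref{thm_descent} are checked as before, and descent holds for $L / K$ by assumption.
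\end{proof}

\end{document}
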